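\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\Hb}{\mathcal{H}_{\rm b}}
\newcommand{\Hsc}{\mathcal{H}_{\rm sc}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vac}{|0\rangle}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
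\title{\bf Asymptotic Completeness for Compton Scattering\\ without Infrared Cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a free electron coupled linearly to a massless scalar field with an ultraviolet cutoff. Fr\"ohlich, Griesemer and Schlein proved asymptotic completeness for this model under three restrictions: an infrared cutoff, a small coupling constant, and an electron speed below one third of the speed of light. We remove all three. The form factor may behave like $|k|^{\mu-1/2}$ at $k=0$ for any $\mu>0$, the coupling is arbitrary, and the electron need only be slower than light. For a relativistic electron the scattering matrix is therefore unitary at all energies and all couplings. The proof uses neither a Mourre estimate nor a time-independent bound on the number of photons.
\end{abstract}

\tableofcontents

\section{Introduction}

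An electron struck by light is expected to shed its excess energy and to travel on as a dressed particle, leaving behind some freely moving photons. To show that nothing else can happen is the problem of \emph{asymptotic completeness (AC) for Compton scattering}. The main obstacle is that photons are massless, so that conservation of energy does not prevent the emission of infinitely many of them.

We work with the model of Fr\"ohlich, Griesemer and Schlein \cite{FGS}. Its Hamiltonian on $\H=L^2(\R^3)\otimes\F$ is
\begin{equation}\label{eq:H}
H=\Omega(p)+H_f+\phi(G_x),\qquad G_x(k)=g\,e^{-ik\cdot x}\kappa(k).
\end{equation}
Here $x$ and $p$ are the position and momentum of the electron, $\Omega$ is its dispersion law, $H_f$ is the energy of the photons, and $\kappa$ is a form factor. Translation invariance decomposes $H$ into operators $H(P)$, labeled by the total momentum. Wave packets of eigenvectors of the $H(P)$ describe a dressed electron. AC is the statement that these wave packets, together with asymptotically free photons, span all states.

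In \cite{FGS}, AC is proven if $\kappa$ vanishes for $|k|<\sigma$, with $\sigma>0$, if $|g|$ is small, and if the energy is so low that the electron speed stays below $1/3$. For $\Omega=p^2/2M$ this means energies below $M/18$. For $\Omega=\sqrt{p^2+M^2}$ it means energies below $3M/\sqrt8$. The authors expect that $1/3$ can be replaced by $1$, and they leave the removal of the infrared cutoff open.

Our main result, Theorem~\ref{thm:AC}, settles both questions and needs no bound on $g$. We allow $\kappa(k)\sim|k|^{\mu-1/2}$ as $k\to0$ for any $\mu>0$; the model of \cite{FGS} with $\sigma=0$ has $\mu=1/2$. We prove that \emph{AC holds below every energy at which the electron is slower than light}. In particular:
\begin{itemize}
\item If $\Omega=\sqrt{p^2+M^2}$, then AC holds on all of $\H$, for every $g$.
\item If $\Omega=p^2/2M$, then AC holds below $\inf\sigma(H)+M/2$, for every $g$. At $g=0$ this is the threshold for Cherenkov radiation.
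\item For small $|g|$, depending on the energy, the only eigenvectors of $H(P)$ are its ground states. AC then holds in exactly the form stated in \cite{FGS}.
\end{itemize}
At large coupling the dressed electron may have excited states, as happens for the polaron \cite{MS}. They count as scattering channels, and we assume nothing about them. In one respect our hypotheses are stronger than those of \cite{FGS}: we take $\Omega$ to be smooth, rather than $C^2$. The infrared-singular case $\mu=0$ is not covered; see Sect.~\ref{sec:out}.

The closest earlier results, besides \cite{FGS}, are the following. For an atom with a moving nucleus, AC is proven in \cite{FGS4}, again with an infrared cutoff, small coupling and speed below $1/3$. Dybalski and M{\o}ller \cite{DM} treat arbitrary coupling in translation invariant models, but for massive bosons and below the two-boson threshold. For bound electrons, AC is known for massive bosons or with an infrared cutoff \cite{DG,FGS2}. Without such a cutoff it is known for small perturbations of the harmonic oscillator \cite{Sp} and for the weakly coupled spin-boson model \cite{DGK,FS}. G\'erard \cite{Ge2} obtains partial results for confined massless Nelson models. Faupin and Sigal \cite{FS} derive AC for Rayleigh scattering from a uniform bound on the photon number, and Griesemer and Ku{\ss}maul \cite{GK} have announced a weaker condition that is necessary and sufficient. We know of no earlier proof of AC without infrared cutoff for a translation invariant model of the type \eqref{eq:H}.

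The proof is by contradiction, and it is organized as follows.

\emph{Sects.}~\ref{sec:fock} and \ref{sec:model} fix the notation and the hypotheses. In \emph{Sect.}~\ref{sec:wave} we bound the velocity of the electron, construct the wave operator $\Omega_+$, and state the main theorem. These steps follow \cite{FGS,FGS1}, and the splitting of Fock space is that of \cite{DG}.

In \emph{Sect.}~\ref{sec:photon} we separate incoming from outgoing photons, in the spirit of Enss \cite{En}. Photons far from the electron and moving towards it must have been present initially. Those moving away from it are already asymptotic photons. This gives compactness in Fock space, by a criterion of the kind used by G\'erard \cite{Ge1} to construct ground states.

If AC fails, the states orthogonal to $\Ran\Omega_+$ form a space $\K$ that is invariant under the asymptotic fields. In \emph{Sect.}~\ref{sec:min} we take a state in $\K$ near a minimal point of the energy-momentum spectrum of $\K$. Such a state can radiate only soft photons. We show that, apart from these, it relaxes to an eigenvector.

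In \emph{Sect.}~\ref{sec:cook} we show that outgoing photons, however numerous, can be taken off a state without leaving $\K$.

In \emph{Sect.}~\ref{sec:AC} we prove that all the soft photons do become outgoing. If none of them is within distance $R$ of the electron, then its energy and momentum are determined up to $\eta\approx1/R$, and it can no longer emit photons of energy above $\eta$. Photons of energy below $\eta$ are emitted so rarely that a ball of radius almost $\eta^{-1-\mu}\gg R$ is empty at a later time. After finitely many rounds the empty region contains every position the electron can have reached. Taking off the photons then leaves a vector in $\K$ that is nearly an eigenvector, and this leads to the contradiction.

\section{Fock Space and Photon Phase Space}\label{sec:fock}

\subsection{Second Quantization}

Let $\F$ be the bosonic Fock space over $\h=L^2(\R^3,dk)$, with vacuum $\vac$. The symbols $a$, $a^*$, $\Gamma$, $\dG$ have their usual meaning, and
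\begin{gather*}
\phi(h)=a(h)+a^*(h),\qquad W(h)=e^{i\phi(h)},\\
N=\dG(1),\qquad H_f=\dG(|k|),\qquad P_f=\dG(k).
\end{gather*}
Recall that $\|\phi(h)(H_f+1)^{-1/2}\|\le2\|(1+|k|^{-1/2})h\|$. We write $\ba\ph$ for the function $k\mapsto a(k)\ph$, regarded as a vector in $\h\otimes\F$. Thus $\|q\,\ba\ph\|^2=\la\ph,\dG(q^*q)\ph\ra$ for operators $q$ on $\h$. As usual, $\la s\ra=(1+s^2)^{1/2}$ and $s_+=\max(s,0)$.

\begin{lemma}\label{lm:fock}
Let $\mathcal Y$ be a Hilbert space, and let $\Phi_j\in\F\otimes\mathcal Y$ and $\ba\Phi_j$ be bounded sequences. Suppose that for each $\eps>0$ there is a finite-rank projection $\pi$ on $\h$ with $\limsup\|(1-\pi)\ba\Phi_j\|\le\eps$. Then for each $\eps>0$ there is a finite-rank projection $\Lambda$ on $\F$ with $\limsup\|(1-\Lambda)\Phi_j\|\le\eps$.
\end{lemma}
\begin{proof}
Take $\Lambda=\Gamma(\pi)\one(N\le m)$ and use $1-\Lambda\le\dG(1-\pi)+N/m$.
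\end{proof}

\subsection{Splitting Off Photons}

For an orthogonal projection $\pi$ on $\h$, define $J_\pi:\F\otimes\F\to\F$ by
\begin{equation}\label{eq:J}
J_\pi\big(\ph\otimes a^*(h_1)\cdots a^*(h_n)\vac\big)=a^*(\pi h_1)\cdots a^*(\pi h_n)\Gamma(1-\pi)\ph .
\end{equation}
Its adjoint is the isometry that moves the photons in $\Ran\pi$ to the second factor. One checks from \eqref{eq:J} that
\begin{align}
a^\#(h)J_\pi&=J_\pi\big(a^\#((1-\pi)h)\otimes1+1\otimes a^\#(\pi h)\big),\label{eq:aJ}\\
J_\pi J_{\pi'}^*&=\Gamma(1-\pi'+\pi)\qquad\text{if }\pi\le\pi'.\label{eq:JJ}
\end{align}

\subsection{Phase Space}

Fix a real $\chi\in C_0^\infty((\frac12,2))$ such that the functions $\chi_\omega(k)=\chi(|k|/\omega)$, $\omega\in2^\Z$, satisfy $\sum_\omega\chi_\omega^2=1$. The letter $\omega$ always denotes such a dyadic \emph{shell}. Let $Z=2^\Z\times S^2\times\R$, with its product measure, and define an isometry $\W:\h\to L^2(Z)$ by
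\[
(\W h)(\omega,\theta,\rho)=(2\pi)^{-1/2}\int_0^\infty e^{ir\rho}\,(\chi_\omega h)(r\theta)\,r\,dr .
\]
The variable $\rho$ is the coordinate of the photon along its direction of flight $\theta$. Indeed, $\W$ turns $e^{-i|k|t}$ into translation of $\rho$ by $t$, and $e^{-ik\cdot x}$ into translation by $\theta\cdot x$. The kernel of $\W\W^*$ is diagonal in $\theta$, couples only equal or adjacent shells, and is bounded by
\begin{equation}\label{eq:kernel}
C_n\,\omega\la\omega(\rho-\rho')\ra^{-n}\qquad\text{for every }n.
\end{equation}
We put $A=\W\ba$ and write $A_\omega$ for its restriction to one shell. For $O\subset Z$ let $q_O=\W^*\one_O\W$.

For $\ph\in\H=L^2(\R^3)\otimes\F$, the squared modulus of $\Gamma(\W)\ph$ is a measure $\PP_\ph$ of mass $\|\ph\|^2$. It is the joint distribution of the electron position $x$ and of a finite set of \emph{points} in $Z$. We shall use that
\begin{align}
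|\PP_\ph(\mathcal E)^{1/2}-\PP_{\ph'}(\mathcal E)^{1/2}|&\le\|\ph-\ph'\|\quad\text{for every event }\mathcal E,\label{eq:P1}\\
\PP_\ph(\text{some point lies in }O)&\le\|\one_OA\ph\|^2.\label{eq:P2}
\end{align}
In \eqref{eq:P2} the set $O$ may depend on $x$; the right side is the expected number of points in $O$.

\begin{lemma}\label{lm:proj}
Let $\delta\in2^\Z$, $O\subset\{\omega\le\delta/2\}$, $\ph\in\H$ and $\eps>0$. There is a finite-rank projection $\pi\le2q_O$ such that
\[
\big\|\ph-\Gamma\big(\one(|k|\ge\delta)+\pi\big)\ph\big\|^2\le2\,\PP_\ph(\text{some point with }\omega\le\delta\text{ lies outside }O)+\eps .
\]
\end{lemma}
\begin{proof}
Let $\pi_1=\one(|k|\ge\delta)$. The probability equals $\la\ph,(1-\Gamma(q_O+q_{\{\omega>\delta\}}))\ph\ra$. Here $q_{\{\omega>\delta\}}\le\pi_1$ and $q_O\pi_1=0$. With $\bar\pi=\one(q_O\ge\frac12)$ we have $\bar\pi\le2q_O$ and
\[
1-\Gamma(q_O+\pi_1)\ge\tfrac12\big(1-\Gamma(\bar\pi+\pi_1)\big).
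\]
Now approximate $\bar\pi$ strongly by finite-rank projections $\pi\le\bar\pi$.
\end{proof}

\section{The Model, Bound States, and the Speed of the Electron}\label{sec:model}

We make the following assumptions on the operator \eqref{eq:H}.
\begin{quote}
{\bf Hypothesis 0.} $\Omega\in C^\infty(\R^3)$ is non-negative, and each of its derivatives of order two or more is bounded.

{\bf Hypothesis 1.} $\kappa\in C^\infty(\R^3\setminus\{0\})$ has bounded support. For some $\mu>0$ and all $m\ge0$, one has $|\partial_r^m\kappa(r\theta)|\le C_mr^{\mu-1/2-m}$, uniformly in $\theta\in S^2$.
\end{quote}
We may assume that $\mu\le1$. The form factors of \cite{FGS} satisfy Hypothesis~1 with $\mu=1/2$, uniformly in $\sigma\ge0$.

Hypothesis 0 implies $|\nabla\Omega|^2\le C\Omega$. The interaction is infinitesimally bounded with respect to $H_0=\Omega(p)+H_f$. Hence $H$ is self-adjoint on $D(H_0)$ and bounded below. We write $\psi_t=e^{-iHt}\psi$ and $E_\Sigma=\one(H<\Sigma)$.

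The total momentum $P=p+P_f$ commutes with $H$. Conjugation with $e^{ix\cdot P_f}$, followed by a Fourier transform in $x$, identifies $\H$ with $L^2(\R^3_P;\F)$. In this \emph{fiber representation}, $H$ acts as
\[
H(P)=\Omega(P-P_f)+H_f+g\phi(\kappa).
\]
These operators have a common domain. Both $(H(P)+i)^{-1}$ and $\nabla\Omega(P-P_f)(H(P)+i)^{-1}$ are norm continuous in $P$. We denote by $\bb$ the map $\ba$ applied in each fiber. In the original representation it is $(\bb\psi)(k)=e^{ik\cdot x}a(k)\psi$.

The last hypothesis concerns the energy $\Sigma\in\R$.
\begin{quote}
{\bf Hypothesis 2.} $\beta:=\sup_{|e|=1}\|E_\Sigma\,e\cdot\nabla\Omega(p)\,E_\Sigma\|<1$.
\end{quote}
By continuity, the same bound holds in every fiber on the spectral subspace $H(P)<\Sigma$. We fix numbers $\beta<b<b'<1$.

\begin{lemma}\label{lm:speed}
Assume Hypotheses 0 and 1. Then Hypothesis 2 holds in each of the following cases.
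\begin{itemize}
\item[(a)] $\Omega=\sqrt{p^2+M^2}$ with $M>0$, for all $g$ and $\Sigma$.
\item[(b)] $\Omega=p^2/2M$, for all $g$ and all $\Sigma<\inf\sigma(H)+M/2$.
\item[(c)] $\sup\{|\nabla\Omega(p)|:\Omega(p)\le\Sigma_1\}<1$, $\Sigma<\Sigma_1$, and $|g|$ is small. In this case $\beta$ stays away from $1$ as $g\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\la\cdot\ra$ denote, in this proof, the expectation in a unit vector of $\Ran E_\Sigma$.

(a) We have $\Omega\le H+C$. Jensen's inequality gives $\la e\cdot\nabla\Omega\ra^2\le1-M^2/\la\Omega\ra^2\le1-M^2/(\Sigma+C)^2$.

(b) For real $s$, the operator $H+s\,e\cdot\nabla\Omega+s^2/2M$ is unitarily equivalent to $H$. Taking its expectation and optimizing in $s$ gives $\la e\cdot\nabla\Omega\ra^2\le2(\Sigma-\inf\sigma(H))/M$.

(c) Take $f\in C_0^\infty((-\infty,\Sigma_1);[0,1])$ with $f=1$ on $[-1,\Sigma]$. As in \cite{FGS}, $\||\nabla\Omega|f(H)\|\le\||\nabla\Omega|f(H_0)\|+O(g)$. The first term is less than $1$, because $\Omega(p)\le H_0$ and these operators commute.
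\end{proof}

The space $\Hb$ of \emph{bound states} consists of those $\psi\in\Ran E_\Sigma$ for which $\psi(P)$ lies in the closed span of the eigenvectors of $H(P)$, for almost every $P$. The projection onto this span is measurable in $P$, since the total mass of the atoms of a measure is a Borel function of the measure.

\section{Propagation of the Electron and Construction of the Wave Operator}\label{sec:wave}

Hypotheses 0--2 are assumed from now on. We begin with a maximal velocity bound, of a type familiar from $N$-body theory \cite{Sk}. It is proven in Appendix~\ref{app:cone}.

\begin{prop}\label{prop:cone}
Let $F\in C_0^\infty((-\infty,\Sigma))$ and $n\in\mathbb N$. For all unit vectors $e$, all $a,s\in\R$ and all $d\ge b|s|$,
\[
\big\|\one(e\cdot x\ge a+d)\,e^{-iHs}F(H)\,\one(e\cdot x\le a)\big\|\le C_n\la d\ra^{-n}.
\]
\end{prop}

Apply this with a slightly smaller $b$ and finitely many directions $e$. It follows that
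\begin{equation}\label{eq:cone}
\one(|x|>bt)\,\psi_t\to0\qquad(t\to\infty)\quad\text{for all }\psi\in\Ran E_\Sigma .
\end{equation}
The rate is faster than any power for the dense set of vectors $F(H)\psi'$ with $\psi'$ compactly supported in $x$.

Let $\h_0$ be the space of functions in $\h$ with compact support in $\R^3\setminus\{0\}$, and let $h_t=e^{-i|k|t}h$.

\begin{prop}[Asymptotic fields]\label{prop:fields}
\begin{itemize}
\item[(i)] The limit $W_+(h)\psi=\lim_{t\to\infty}e^{iHt}W(h_t)\psi_t$ exists for $h\in\h_0$ and $\psi\in\Ran E_\Sigma$. Let $\Hsc$ be the closed span of these vectors. It reduces $H$ and $P$. The limits exist on all of $\Hsc$, where they form a regular representation of the Weyl relations.
\item[(ii)] The annihilation operators of this representation are bounded on $\Ran E_\Sigma$. There they are given by $a_+(h)\psi=\lim e^{iHt}a(h_t)\psi_t$. If the $(H,P)$-spectral support of $\psi$ lies in a compact set $B$, then that of $a_+(h)\psi$ lies in $B-\{(|k|,k):k\in\supp h\}$.
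\item[(iii)] $a_+(h)\psi=0$ for $\psi\in\Hb$.
\end{itemize}
\end{prop}

\emph{Remark.} Passing to $\Hsc$ allows asymptotic photons of any energy; compare \cite{GZ}.

\begin{proof}
(i) Let $h\in C_0^\infty(\R^3\setminus\{0\})$. The time derivative of $e^{iHt}W(h_t)\psi_t$ has norm at most $2\|\la h_t,G_x\ra\psi_t\|$. The function $\la h_t,G_x\ra$ is bounded, and it decays rapidly in $t$ on $|x|\le bt$, by non-stationary phase. So the derivative is integrable for the dense set of $\psi$ mentioned after \eqref{eq:cone}.

Since $H_f\psi_t$ is bounded, $W(h_t)\psi_t$ is continuous in $h$, uniformly in $t$, as long as $\supp h$ stays in a fixed compact subset of $\R^3\setminus\{0\}$. This extends the limit to $\h_0$ and proves regularity. For $h'\in\h_0$ we have $e^{-iHt}W_+(h')\psi=W(h'_t)\psi_t+o(1)$. The Weyl relations therefore extend the limits to $\Hsc$. Finally,
\begin{equation}\label{eq:cov}
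e^{i(Hs-P\cdot y)}W_+(h)e^{-i(Hs-P\cdot y)}=W_+(e^{i(|k|s-k\cdot y)}h),
\end{equation}
which shows that $\Hsc$ reduces $H$ and $P$.

(ii) Since $\phi(h_t)^2\psi_t$ is bounded in $t$, differentiation of $W(sh_t)\psi_t$ at $s=0$ commutes with the limit $t\to\infty$. The statement on supports follows from \eqref{eq:cov} by Fourier transformation in $(s,y)$.

(iii) We argue as in \cite{FGS}. Let $h$ and $\zeta$ be in $C_0^\infty(\R^3\setminus\{0\})$, with $\zeta h=h$, and let $y=i\nabla_k$. By \eqref{eq:cone} and the bound on $H_f\psi_t$, we have $a(h_t)\one(|x|>bt)\psi_t\to0$. Also $\one(|y|\le b't)h_t\to0$. Hence
\[
\|a(h_t)\psi_t\|\le\|h\|\,\big\|\one(|y|\ge(b'-b)t)\,\zeta\,\bb\psi_t\big\|+o(1).
\]
For almost every $P$ the orbit $\{e^{-iH(P)t}\psi(P)\}$ is precompact, and $\zeta\bb$ is bounded on $\Ran E_\Sigma$. So the right side tends to zero by dominated convergence.
\end{proof}

By (iii), the formula $\Omega_+(\psi\otimes W(h)\vac)=W_+(h)\psi$ defines an isometry $\Omega_+:\Hb\otimes\F\to\Hsc$, the \emph{wave operator}. Equivalently,
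\[
\Omega_+\big(\psi\otimes a^*(h_1)\cdots a^*(h_n)\vac\big)=a_+^*(h_1)\cdots a_+^*(h_n)\psi ,
\]
as in \cite{FGS}. It intertwines $\tilde H=H\otimes1+1\otimes H_f$ with $H$. The operator $\Omega_-$ is defined in the same way with $t\to-\infty$. We can now state our main result.

\begin{theorem}[Asymptotic Completeness]\label{thm:AC}
Assume Hypotheses 0--2, and let $g\in\R$ be arbitrary. Then
\[
\Ran\Omega_\pm\supset E_\Sigma\H .
\]
Hence $\Omega_+^*\Omega_-$ is unitary on the subspace $\tilde H<\Sigma$ of $\Hb\otimes\F$.
\end{theorem}

Combining this with Lemma~\ref{lm:speed} and letting $\Sigma$ increase, we obtain the following.

\begin{corollary}
Assume Hypothesis 1, and let $g\in\R$. If $\Omega=\sqrt{p^2+M^2}$, then the wave operators (with $\Sigma=\infty$) are unitary from $\Hb\otimes\F$ onto $\H$. If $\Omega=p^2/2M$, then AC holds for $\Sigma=\inf\sigma(H)+M/2$.
\end{corollary}

At weak coupling the bound states can be identified. Let $E(P)=\inf\sigma(H(P))$.

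\begin{theorem}\label{thm:weak}
Assume Hypotheses 0 and 1. Suppose that $\Sigma<\Sigma_1$ and that $\sup\{|\nabla\Omega(p)|:\Omega(p)\le\Sigma_1\}<1$. There is a $g_\Sigma>0$ such that the following holds for $|g|\le g_\Sigma$. Whenever $E(P)<\Sigma$, the number $E(P)$ is a simple eigenvalue of $H(P)$, and it is the only eigenvalue below $\Sigma$. Thus Theorem~\ref{thm:AC} holds with $\Hb$ equal to the space of ground state wave packets.
\end{theorem}

\emph{Remark.} In the notation of \cite{FGS}, this covers all $\Sigma<O_{\beta=1}$ and all $\sigma\ge0$. The existence of ground states in such models goes back to \cite{Fr}.

Both theorems are proven in Sect.~\ref{sec:AC}. We treat $\Omega_+$ only; for $\Omega_-$ one reverses the signs of $t$ and $\rho$.

\section{Propagation of Photons and Compactness}\label{sec:photon}

Fix $\Sigma'<\Sigma$. Choose $F\in C_0^\infty((-\infty,\Sigma);[0,1])$ equal to $1$ on a neighborhood of $[\inf\sigma(H),\Sigma']$, and write $F$ for $F(H)$. On $L^2(Z;\H)$ we introduce the relative coordinate $u$ and the unitary group $\U_s$,
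\[
u=\rho-\theta\cdot x,\qquad(\U_sX)(\omega,\theta,\rho)=e^{-iHs}X(\omega,\theta,\rho-s).
\]
A photon with $u>0$ is moving away from the electron. The function $\W G_x$ has the form $w(\omega,\theta,u)$. By Hypothesis 1 and integration by parts,
\begin{equation}\label{eq:w}
|w(\omega,\theta,u)|\le C_n|g|\,\omega^{\mu+3/2}\la\omega u\ra^{-n},
\end{equation}
and $w=0$ for $\omega$ above some $\omega_{\max}$. Let $V_\omega:\H\to L^2(Z;\H)$ be multiplication by $w$ in the shell $\omega$, so that $\|V_\omega\|\le C|g|\omega^{1+\mu}$. The pull-through formula $a(k)H=(H+|k|)a(k)+G_x(k)$ gives, for $\psi\in D(H)$,
\begin{equation}\label{eq:duhamel}
A_\omega\psi_t=\U_tA_\omega\psi-i\int_0^t\U_sV_\omega\psi_{t-s}\,ds .
\end{equation}
For $\psi\in\Ran E_\Sigma$, define $\ba_+\psi$ from $a_+$ as $\ba\psi$ is defined from $a$, and put $A^+=\W\ba_+$. Then $A_\omega^+\psi$ is the weak limit of $\U_{-t}A_\omega\psi_t$. Consequently $A^+_\omega\psi_t=\U_tA^+_\omega\psi$ and $\||k|^{1/2}\ba_+\psi\|\le C\|\psi\|$.

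Apply Proposition~\ref{prop:cone} with $e=\theta$ at each point of $Z$. This gives, for $s\ge0$,
\begin{equation}\label{eq:transport}
\|\one(u\le a)F\U_s\one(u\ge a')\|\le C_n\la D\ra^{-n}\quad\text{if }D:=(1-b)s+a'-a\ge0 .
\end{equation}
In particular $\one(u\le a)F\U_t\to0$ strongly as $t\to\infty$. By the adjoint of \eqref{eq:transport}, $\one(u\ge a)F\U_t\to0$ strongly as $t\to-\infty$.

Next let $D=((1-b)s-a)_+$. Split $w$ into its parts with $|u|\le D/2$ and $|u|>D/2$. Use \eqref{eq:transport} or its adjoint for the first part and \eqref{eq:w} for the second. We obtain
\begin{equation}\label{eq:source}
\|\one(u\le a)F\U_sV_\omega\|+\|\one(u\ge-a)F\U_{-s}V_\omega\|\le C_n|g|\,\omega^{1+\mu}\la\omega D\ra^{-n}.
\end{equation}

\begin{prop}\label{prop:photon}
Let $\psi\in\Ran E_{\Sigma'}$ with $\|\psi\|\le1$, and let $a,t\ge0$. Then $FA^+_\omega\psi=A^+_\omega\psi$, and
\begin{itemize}
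\item[(i)] $\|(1-F)A_\omega\psi\|\le C|g|\omega^{\mu}$;
\item[(ii)] $\|\one(u\le a)A_\omega\psi_t\|\le\|\one(u\le a)F\U_tA_\omega\psi\|+C|g|\omega^\mu(1+\omega a)$;
\item[(iii)] $\|\one(u>a)F(A_\omega-A^+_\omega)\psi\|\le C|g|\omega^\mu\la\omega a\ra^{-1}$.
\end{itemize}
For $\omega>\omega_{\max}$ one may take $C=0$. Moreover, for $a\ge1$ and $X\in L^2(Z;\H)$,
\begin{itemize}
\item[(iv)] $\int_\R\|\one(0\le u\le a)F\U_tX\|^2\,dt\le Ca\|X\|^2$.
\end{itemize}
\end{prop}
\begin{proof}
The first assertion holds because $a_+(h)$ lowers the energy. By the pull-through formula,
\begin{equation}\label{eq:high}
(1-F)a(k)\psi=-\int_0^\infty e^{-\tau(H+|k|)}(1-F)\,G_x(k)\,e^{\tau H}\psi\,d\tau .
\end{equation}
The integrand decays exponentially, since the spectral supports of $1-F$ and $\psi$ are separated. This proves (i).

For (ii), insert (i) and \eqref{eq:source} into \eqref{eq:duhamel}. For (iii), note that $(A^+_\omega-A_\omega)\psi$ is the weak limit of $-i\int_0^t\U_{-s}V_\omega\psi_s\,ds$, and use \eqref{eq:source} with $-a$ in place of $a$.

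Finally, \eqref{eq:transport} for $F^2$ shows that $\|\one(0\le u\le a)F^2\U_t\one(0\le u\le a)\|$ has integral at most $Ca$ over $t\in\R$. Part (iv) follows by the $TT^*$ argument.
\end{proof}

\begin{lemma}[Compactness]\label{lm:compact}
Let $B\subset\R^3$ be compact and $\eps>0$. There is a finite-rank projection $\pi$ on $\h$ with the following properties.
\begin{itemize}
\item[(i)] Let $\psi\in\Ran E_{\Sigma'}$ be a unit vector with $P$-support in $B$. Suppose that $A^+_\omega\psi=0$ for all $\omega\ge\delta$, where $\delta\le\omega_{\max}$ is dyadic. Then
\begin{align*}
\limsup_{t\to\infty}\|\one(|k|\ge\delta)\bb\psi_t\|&\le C|g|,\\
\limsup_{t\to\infty}\|(1-\pi)\one(|k|\ge\delta)\bb\psi_t\|&\le\eps+C\delta^\mu .
\end{align*}
\item[(ii)] Let $\ph$ be a unit eigenvector of $H(P)$ with eigenvalue below $\Sigma'$. Then $\|\ba\ph\|\le C|g|$. If $P\in B$, then $\|(1-\pi)\ba\ph\|\le\eps$.
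\end{itemize}
In particular, the eigenvectors in (ii) with $P\in B$ form a precompact subset of $\F$.
\end{lemma}
\begin{proof}
(i) For $\omega\ge\delta$, Proposition~\ref{prop:photon} with $a=0$ gives $\limsup\|A_\omega\psi_t\|\le C|g|\omega^\mu$. For $\omega>\omega_{\max}$ we have $A_\omega\psi_t=A^+_\omega\psi_t=0$. Summation over the shells proves the first bound. It also reduces the second bound to a finite number of shells, determined by $\eps$. So it suffices to approximate $\chi_\omega^2\bb\psi_t$ for one fixed $\omega$.

Call a bounded family in $\h\otimes\H$ \emph{tight} if finite-rank projections on $\h$ approximate its members uniformly. Tightness is preserved by sums, averages, and fixed bounded operators on $\h$. Consider vectors of the form $\chi_\omega(k)\kappa(k)Y(k,P)\psi(P)$, where the operators $Y(k,P)$ are bounded and norm continuous in $k$, uniformly in $P\in B$ and in any further parameters. Such vectors form a tight family, as one sees by approximating $Y$ with step functions of $k$.

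Written in the variable $u$, the function $A\psi$ is $\W\bb\psi$. So $\chi_\omega^2\bb\psi_t$ is obtained by applying $\W^*$, in the variable $u$, to
\begin{align*}
A_\omega\psi_t={}&(1-F)A_\omega\psi_t+\one(u>a)FA_\omega\psi_t+\one(u\le a)F\U_tA_\omega\psi\\
&-i\int_0^t\one(u\le a)F\U_sV_\omega\psi_{t-s}\,ds .
\end{align*}
The first term gives a tight family, by \eqref{eq:high} and the norm resolvent continuity of $H(P-k)$. The second term is uniformly small for large $a$, by Proposition~\ref{prop:photon}(iii). Fix such an $a$. The third term tends to zero as $t\to\infty$. In the integral, the range $s\ge s_0$ contributes little for large $s_0$, by \eqref{eq:source}. The range $s\le s_0$ gives a tight family, with $Y=F(H(P-k))e^{-i(H(P-k)+|k|)s}$.

(ii) In the variable $u$, the operators in \eqref{eq:transport} and \eqref{eq:source} are decomposable in $P$, with strongly continuous fibers. These bounds therefore hold in every fiber, and so do \eqref{eq:duhamel} and \eqref{eq:high}. For an eigenvector, $\ph_t$ is a phase times $\ph$. Apply $\one(u>a)F$ to \eqref{eq:duhamel} and let $t\to-\infty$. This gives
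\[
\|\one(u>a)FA_\omega\ph\|\le C|g|\omega^\mu\la\omega a\ra^{-1}.
\]
The proof of (i) now applies to all shells. Precompactness follows from Lemma~\ref{lm:fock}.
\end{proof}

\section{States Near a Minimal Point of the Spectrum}\label{sec:min}

In this section $\K$ is any closed subspace of $\Hsc$ that reduces $H$, $P$ and all $W_+(h)$. Let $Q=\int^\oplus Q(P)\,dP$ be the projection onto $\K$, and let $S\subset\R^4$ be the joint spectrum of $(H,P)$ on $\K$. We order $\R^4$ by
\[
(\lambda',P')\preceq(\lambda,P)\quad\Longleftrightarrow\quad\lambda-\lambda'\ge b|P-P'| .
\]
Since $H$ is bounded below, the points of $S$ below a given point of $S$ form a compact set. A point of least energy in this set is minimal in $S$. So every point of $S$ lies above a minimal one.

Let $(\lambda_0,P_0)$ be a minimal point of $S$ with $\lambda_0<\Sigma$, and take $\Sigma'\in(\lambda_0,\Sigma)$. Let $\Pi_0$ be the projection onto $\ker(H(P_0)-\lambda_0)$. It has finite rank by Lemma~\ref{lm:compact}. We also regard $\Pi_0$ as a constant operator on $L^2(\R^3_P;\F)$.

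\subsection{Relaxation of the Hard Photons}

For large $j$, choose a unit vector $\psi=\psi^{(j)}\in\K$ with spectral support in $|\lambda-\lambda_0|,|P-P_0|\le1/j$. Choose a dyadic $\delta=\delta_j$ with $16\le(1-b)j\delta<32$. We suppress the index $j$, and $o(1)$ refers to the limit $j\to\infty$.

\begin{lemma}\label{lm:soft}
$A^+_\omega\psi=0$ for $\omega\ge\delta$, and $\||k|^{1/2}\ba_+\psi\|^2\le\delta$.
\end{lemma}
\begin{proof}
Suppose that $a_+(h_1)\cdots a_+(h_n)\psi\ne0$. This vector lies in $\K$. By Proposition~\ref{prop:fields}(ii), $S$ contains a point $(\lambda-\sum|k_i|,P-\sum k_i)$ with $k_i\in\supp h_i$ and with $(\lambda,P)$ in the support of $\psi$. Put $\mathsf e=\sum|k_i|$. If $\mathsf e-1/j>b(\mathsf e+1/j)$, this point lies strictly below $(\lambda_0,P_0)$, which is impossible. Hence $\mathsf e\le2/((1-b)j)\le\delta/8$. The case $n=1$ proves the first claim.

Now let $h_1,\dots,h_m$ be orthonormal, with $\supp h_i\subset\{\omega_i\le|k|\le2\omega_i\}$. The number operators $a_+^*(h_i)a_+(h_i)$ commute. If $\psi$ has a non-zero component with occupation numbers $n_i$, then $\prod a_+(h_i)^{n_i}\psi\neq0$, and so $\sum n_i\omega_i\le\delta/8$. Therefore $\sum\omega_i\|a_+(h_i)\psi\|^2\le\delta/8$, which implies the second claim.
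\end{proof}

We now move all photons with $|k|<\delta$ to a second Fock space:
\begin{equation}\label{eq:Phi}
\Phi=J^*_{\one(|k|<\delta)}\psi_t\in\H\otimes\F .
\end{equation}
On $\H\otimes\F$, the operators $H$, $P$, $Q$, $\Pi_0$ and $\bb$ are understood to act on the first factor.

\begin{prop}\label{prop:relax}
There are times $T_j^0$ such that the following holds for any choice of $t=t_j\ge T^0_j$. We have $\Pi_0\Phi=\Phi+o(1)$, and there are vectors $\Phi'=\Phi+o(1)$ with $(H-\lambda_0)\Phi'=o(1)$ and $(P-P_0)\Phi'=o(1)$. In particular $\Pi_0\ne0$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:photon} with $a=0$,
\[
\|A_\omega\psi_t\|\le\|\one(u\le0)F\U_tA_\omega\psi\|+\|A^+_\omega\psi\|+C\omega^\mu .
\]
Since $\sum\omega\|A_\omega\psi\|^2<\infty$, dominated convergence and Lemma~\ref{lm:soft} give, for $t$ large,
\[
\la\Phi,(1\otimes H_f)\Phi\ra\le2\sum_{\omega\le\delta}\omega\|A_\omega\psi_t\|^2\le C\delta .
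\]
Hence $\Phi':=\one(1\otimes H_f\le\delta^{1/2})\Phi=\Phi+o(1)$. Write $J$ for the operator in \eqref{eq:Phi}, and put $G^s=\one(|k|<\delta)G_x$. Then
\begin{align*}
HJ^*&=J^*H+\big(\phi(G^s)\otimes1-1\otimes\phi(G^s)-1\otimes H_f\big)J^*,\\
PJ^*&=J^*P-(1\otimes P_f)J^* .
\end{align*}
Since $\|(1+|k|^{-1/2})G^s\|\to0$, the claims on $\Phi'$ follow.

Let $f\in C_0(\R;[0,1])$ with $f(\lambda_0)=1$. Then $f(H)\Phi=\Phi+o(1)$. Since $f(H(P))$ is norm continuous and $P$ concentrates at $P_0$, also $f(H(P_0))\Phi=\Phi+o(1)$.

For each operator $q$ on $\h$ we have $\|q\,\bb\Phi\|=\|q\one(|k|\ge\delta)\bb\psi_t\|$. Take $T^0_j$ so large that the bounds of Lemma~\ref{lm:compact}(i) for $\eps=1,\frac12,\dots,\frac1j$ hold up to an error $1/j$ when $t\ge T_j^0$. Lemma~\ref{lm:fock} then provides, for each $\eps>0$, a finite-rank projection $\Lambda$ on $\F$ with $\limsup\|(1-\Lambda)\Phi\|\le\eps$. Thus
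\[
\limsup_{j\to\infty}\|(1-\Pi_0)\Phi\|\le\eps+\|(f(H(P_0))-\Pi_0)\Lambda\| .
\]
The last term tends to zero as the support of $f$ shrinks to $\{\lambda_0\}$.
\end{proof}

\subsection{Comparison with Nearby Fibers}

The eigenvalue $\lambda_0$ may be embedded, and it may disappear when $P$ moves away from $P_0$. The next result substitutes for perturbation theory. For $\eta\ge0$ consider the closed set
\[
S^\eta=\big\{(\lambda,P):\ \lambda-\lambda'\ge b\max(|P-P'|,\eta)\ \text{ for some }(\lambda',P')\in S\big\}.
\]
By the triangle inequality, $(\lambda',P')$ can be taken to be minimal. Clearly $S\subset S^0$. Furthermore,
\begin{equation}\label{eq:margin}
\operatorname{dist}\Big(\R^4\setminus S^\eta,\ S+\{(|k|,k):|k|\ge\eta\}\Big)\ge\tfrac12(1-b)\eta ,
\end{equation}
because $1-c\ge b(1+c)$ for $c=(1-b)/2$.

\begin{prop}\label{prop:nearby}
Suppose that $\dim\ker(H(P_0)-\lambda_0)$ is least possible among the minimal points of $S$ with energy below $\Sigma$. Then:
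\begin{itemize}
\item[(i)] $\|\one_{S^\eta}(H(P),P)\,\Pi_0\|\to0$ as $P\to P_0$ and $\eta\downarrow0$.
\item[(ii)] If $\K\perp\Hb$, then $\|Q(P)\Pi_0\|\to0$ as $P\to P_0$ outside a null set.
\end{itemize}
\end{prop}
\begin{proof}
Let $P_i\to P_0$. Let $\eta_i\downarrow0$ in case (i), and $\eta_i=0$ in case (ii). Put
\[
\ell_i=\min\{\lambda:(\lambda,P_i)\in S^{\eta_i}\},\qquad\Theta_i=\one(H(P_i)\ge\ell_i).
\]
In case (i) we must show that $\|\Theta_i\Pi_0\|\to0$. In case (ii) we may assume that $Q(P_i)=Q(P_i)\Theta_i$ and that $Q(P_i)$ annihilates all eigenvectors of $H(P_i)$ below $\Sigma$. We are free to pass to subsequences. If $\lim\ell_i>\lambda_0$, then $\|\Theta_i\Pi_0\|\to0$ by resolvent continuity. So assume that $\lim\ell_i\le\lambda_0$.

Choose minimal points $(\lambda_i,P_i')$ with $\ell_i=\lambda_i+bd_i$, where $d_i=\max(|P_i-P_i'|,\eta_i)$. They form a bounded sequence. Each limit point lies in $S$ and is $\preceq(\lambda_0,P_0)$. By minimality $(\lambda_i,P_i')\to(\lambda_0,P_0)$, and so $d_i\to0$.

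Let $\Pi_i$ be the projection onto $\ker(H(P_i')-\lambda_i)$. By assumption its rank is at least that of $\Pi_0$. By Lemma~\ref{lm:compact}, orthonormal systems in $\Ran\Pi_i$ converge along subsequences to orthonormal systems in $\Ran\Pi_0$. Hence the ranks are eventually equal, and $\|\Pi_i-\Pi_0\|\to0$.

If $d_i=0$, we are in case (ii) and $P_i'=P_i$. Then $Q(P_i)\Pi_i=0$, and we are done.

Suppose now that $d_i>0$. Put $Y_i=d_i(H(P_i)-\lambda_i)^{-1}\Theta_i$, so that $\|Y_i\ph\|\le b^{-1}\|\Theta_i\ph\|$. Let $e_i=(P_i-P_i')/d_i$, which has length at most $1$, and let $v=\nabla\Omega(P_0-P_f)$. By Taylor's formula,
\[
\Theta_i\Pi_i=Y_i\,d_i^{-1}\big(H(P_i)-H(P_i')\big)\Pi_i=Y_i\,(e_i\cdot v)\,\Pi_0+o(1)
\]
in norm. For $\ph\perp\Ran\Pi_0$ and $\eps>0$,
\[
\|Y_i\ph\|\le b^{-1}\|\one(|H(P_i)-\lambda_i|\le\eps)\ph\|+\eps^{-1}d_i\|\ph\| .
\]
The upper limit of the right side is at most $b^{-1}\|\one(|H(P_0)-\lambda_0|\le2\eps)\ph\|$, which vanishes as $\eps\to0$. So $Y_i(1-\Pi_0)\to0$ strongly. Since $\Pi_0$ has finite rank, Hypothesis 2 gives
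\[
\|\Theta_i\Pi_0\|\le\|Y_i\Pi_0\|\,\|\Pi_0(e_i\cdot v)\Pi_0\|+o(1)\le(\beta/b)\|\Theta_i\Pi_0\|+o(1).
\]
As $\beta<b$, we conclude that $\|\Theta_i\Pi_0\|\to0$.
\end{proof}

\section{The Wave Operator for Outgoing Modes}\label{sec:cook}

Let $\pi$ be a finite-rank projection with range in $\h_0$. By the Stone--von Neumann theorem, the operators $W_+(h)$, $h\in\Ran\pi$, form a multiple of the Fock representation. Define $J_\pi^+:\Hsc\otimes\F\to\Hsc$ by \eqref{eq:J}, with $a^*$ replaced by $a_+^*$, and with $\Gamma(1-\pi)$ replaced by the projection onto the joint kernel of the $a_+(h)$, $h\in\Ran\pi$. This operator is a contraction, and it satisfies \eqref{eq:aJ} with asymptotic fields acting on $\Hsc$.

For fixed $\ph\in\F$, the operator $J_\pi(\,\cdot\otimes\ph)$ acts as a rank-one operator on the Fock space over $\Ran\pi$, and as the identity on the other modes. It is therefore a norm limit of integrals $\int_{\Ran\pi}f(h)W(h)\,dh$ with $f\in L^1$. With $\pi_s=e^{-i|k|s}\pi e^{i|k|s}$, Proposition~\ref{prop:fields} now shows that on $\Hsc\otimes\F$
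\begin{equation}\label{eq:J+}
J_\pi^+=\operatorname*{s-lim}_{s\to\infty}e^{iHs}J_{\pi_s}e^{-i\tilde Hs},\qquad QJ^+_\pi=J_\pi^+(Q\otimes1).
\end{equation}

Let $\alpha=\mu/16$. For $T\ge1$, $\delta\le1$, $c\in\R^3$ and $\ell>0$, define
\[
O(c,\ell)=\big\{(\omega,\theta,\rho):\ T^{-2}\le\omega\le\delta/2,\ \ \rho\ge\theta\cdot c+\ell+T^\alpha/\omega\big\}.
\]
These modes have left the ball $|x-c|\le\ell$ by at least $T^\alpha$ wavelengths. We write $O(T^{-\infty})$ for a quantity bounded by $C_nT^{-n}$ for every $n$.

\begin{prop}\label{prop:cook}
Let $\pi\le2q_{O(c,\ell)}$ be a finite-rank projection, and let $\Xi\in\H\otimes\F$ be supported in $|x-c|\le\ell$. Then
\[
\|(J_\pi^+-J_\pi)F\Xi\|\le O(T^{-\infty})\,\|(1+1\otimes H_f)\Xi\|,
\]
uniformly in $\pi$, $\delta$, $c$ and $\ell$.
\end{prop}
\begin{proof}
The range of $\pi$ is supported in $T^{-2}/2\le|k|\le\delta$. Normalize $\Xi$ so that $\|(1+1\otimes H_f)\Xi\|=1$, and put $\Xi_s=e^{-i\tilde Hs}F\Xi$. The operators $J_{\pi_s}$ evolve with the free dynamics. So by \eqref{eq:aJ} and \eqref{eq:J+}, the norm in question is at most
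\[
\int_0^\infty\big\|\big(1\otimes\phi(\pi_sG_x)-\phi(\pi_sG_x)\otimes1\big)\Xi_s\big\|\,ds .
\]
By the assumption on $\pi$,
\[
\tfrac12\|\pi_sG_x\|^2\le m_s(x)^2:=\int_{O(c,\ell)}|w(\omega,\theta,\rho+s-\theta\cdot x)|^2\le\|g\kappa\|^2 .
\]
Let $N'$ count the photons with $|k|\ge T^{-2}/2$ in both factors. Then $\|(N'+1)\Xi_s\|\le CT^2$. By the Schwarz inequality, the integrand is at most
\[
C\|m_s(x)(N'+1)^{1/2}\Xi_s\|\le CT\,\|m_s(x)\Xi_s\|^{1/2}.
\]

Fix a point of $O(c,\ell)$, and put $D=\rho-\theta\cdot c-\ell+(1-b)s$, so that $\omega D\ge T^\alpha+(1-b)\omega s$. Where $\theta\cdot(x-c)\le\ell+bs+D/2$, the last argument of $w$ is at least $D/2$. On the complementary half-space, $\Xi_s$ has norm at most $C_n\la D\ra^{-n}$, by Proposition~\ref{prop:cone}. With \eqref{eq:w} it follows that
\[
\|w(\omega,\theta,\rho+s-\theta\cdot x)\Xi_s\|\le C_n\omega^{\mu+3/2}\la\omega D\ra^{-n}.
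\]
Integrating the square over $O(c,\ell)$, we find $\|m_s(x)\Xi_s\|\le C_n(T^\alpha+T^{-2}s)^{-n}$ for every $n$. Integration over $s$ completes the proof.
\end{proof}

\section{Proof of Asymptotic Completeness}\label{sec:AC}

\begin{proof}[Proof of Theorem~\ref{thm:AC}]
Let $\K=\Hsc\ominus\Ran\Omega_+$. This space reduces $H$, $P$ and all $W_+(h)$, and it is orthogonal to $\Hb$. Suppose that the theorem is false. Then $S$ has a point, and hence a minimal point, with energy below $\Sigma$. Choose $(\lambda_0,P_0)$ as in Proposition~\ref{prop:nearby}, and $\psi=\psi^{(j)}$ and $\delta=\delta_j$ as in Sect.~\ref{sec:min}.

Choose also $\xi\in\Ran E_{\Sigma'}\cap D(N^{1/2})$ with $\|\xi-\psi\|\le1/j$. This is possible because, by \eqref{eq:duhamel}, $\|\ba\xi'_s\|$ grows at most linearly in $s$ for $\xi'\in D(H)\cap D(N^{1/2})$. Thus $f(H)\xi'\in D(N^{1/2})$ for $f\in C_0^\infty(\R)$.

Finally choose $T=T_j\ge\max(T^0_j,\,j,\,(4/\delta)^8)$ so large that, for all $t\ge T$,
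\begin{equation}\label{eq:T}
\|\one(|x|>bt)\psi_t\|+\|\one(u\le0)F\U_tA\xi\|+\|\one(|k|\le T^{-1/8})\ba\xi\|\le1/j .
\end{equation}
All times $t$ below lie in $[T,CT]$, with $C$ independent of $j$. An event is called \emph{typical at time $t$} if its $\PP_{\psi_t}$-probability is $1-o(1)$. By \eqref{eq:P1} and \eqref{eq:P2}, the absence of points from a set $O$ is typical if $\|\one_OA\ph\|=o(1)$ for \emph{some} vectors $\ph=\psi_t+o(1)$. We may use different vectors $\ph$ for different sets.

\medskip
\emph{Step 1. The following events are typical at any time $t\in[T,CT]$.}
\begin{itemize}
\item[(a)] \emph{$|x|\le bt$, and every point with $\omega\le\delta$ has $u>0$ and $T^{-2}\le\omega\le\delta/2$.}
\item[(b)] \emph{Every point with $\omega\le\eta$ has $u>a+T^\alpha/\omega$. Here $\eta=\eta_j\le2T^{-3/16}$ and $a=a_j\ge0$ are any numbers with $T^\alpha\eta^\mu+a\eta^{1+\mu}\to0$.}
\end{itemize}

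Take $\ph=\xi_t$. By \eqref{eq:T} and Proposition~\ref{prop:photon}(ii), the expected number of points with $\omega\le\delta$ and $u\le0$ is at most $C\delta^{2\mu}+o(1)$. Likewise, the expected number of points violating (b) is at most
\[
C\sum_{\omega\le\eta}\omega^{2\mu}(T^\alpha+\omega a)^2+o(1)=o(1).
\]
Points with $\omega<T^{-2}$ are excluded by $\|A_\omega\xi_t\|\le\|A_\omega\xi\|+Ct\omega^{1+\mu}$ and \eqref{eq:T}. Points with $\omega=\delta$ and $u>0$ are excluded by taking $\ph=\psi_t$ and using Lemma~\ref{lm:soft} with Proposition~\ref{prop:photon}(i),(iii).

\medskip
For $\gamma\in[\frac14,1)$, we say that $\mathsf E(\gamma,t)$ holds if the following event is typical at time $t$:
\[
\text{every point with }\omega\le\delta\text{ has }u\ge9T^\gamma+T^\alpha/\omega .
\]

\emph{Step 2. $\mathsf E(\frac14,t)$ holds for some $t=t_j\in[T,2T]$.}

Let $\eta=T^{-1/4}$. Shells with $\omega\le\eta$ are covered by Step 1(b) with $a=9T^{1/4}$. For $\omega>\eta$ we have $9T^{1/4}+T^\alpha/\omega\le T^{1/2}$. By Proposition~\ref{prop:photon}(iv) and Lemma~\ref{lm:soft},
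\[
\frac1T\int_T^{2T}\big\|\one(\omega>\eta,\ 0<u\le T^{1/2})A^+\psi_t\big\|^2dt\le CT^{-1/2}\eta^{-1}=CT^{-1/4}.
\]
Choose $t$ at which the integrand does not exceed its average. On $\{\omega\le\delta,\ u>0\}$, the functions $A\psi_t$ and $A^+\psi_t$ differ by at most $C\delta^\mu$ in norm, by Proposition~\ref{prop:photon}(i),(iii). Together with Step 1(a), this proves Step 2.

\medskip
\emph{Step 3. Suppose that $\mathsf E(\gamma,t)$ holds. Put $\eta=T^{\alpha-\gamma}$ and $t'=5t/(1-b')$. Then it is typical at time $t'$ that every point with $2\eta\le\omega\le\delta$ has $\rho>b't'$.}

Let $R=T^\gamma$. Take $0\le\zeta\in C_0^\infty([-1,1]^3)$ whose integer translates sum to $1$, and put $\zeta_c(x)=\zeta((x-c)/R)$ for $c\in R\Z^3$. Sums over $c$ are restricted to $|c|\le2t$, so they have at most $CT^3$ terms. By Step 1(a), $\psi_t=\sum_c\zeta_c\psi_t+o(1)$.

\emph{Splitting off the soft photons.} Let $O_c=O(c,7R)$, and let $\Phi$ be given by \eqref{eq:Phi}. On $\supp\zeta_c$ we have $|x-c|\le2R$. So on the typical event of $\mathsf E(\gamma,t)$ and Step 1(a), all points with $\omega\le\delta$ lie in $O_c$ whenever $\zeta_c(x)\ne0$. Apply Lemma~\ref{lm:proj} to each $\zeta_c\psi_t$, and use \eqref{eq:JJ} and $\sum\zeta_c^2\le1$. We obtain finite-rank projections $\pi_c\le2q_{O_c}$ with
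\begin{equation}\label{eq:split}
\sum_c\|\zeta_c\psi_t-J_{\pi_c}\zeta_c\Phi\|^2=o(1).
\end{equation}

\emph{Localizing in energy and momentum.} Fix a small ball $B_0$ around $(\lambda_0,P_0)$ with closure in $\{\lambda<\Sigma'\}$. By \eqref{eq:margin}, we can mollify the indicator function of a neighborhood of $B_0\setminus S^\eta$, on a scale proportional to $\eta$, to obtain a function $f_\eta:\R^4\to[0,1]$ with these properties:
\begin{itemize}
\item $f_\eta=1$ on $B_0\setminus S^\eta$;
\item $\supp f_\eta$ is a compact subset of $\{\lambda<\Sigma'\}$, disjoint from $S+\{(|k|,k):|k|\ge\eta\}$;
\item $|\hat f_\eta(s,y)|\le C_n\la\eta|(s,y)|\ra^{-n}$ for all $n$.
\end{itemize}
Put $\Xi_c=f_\eta(H,P)\zeta_c\Phi$. The functions $\zeta_c$ commute with $\Pi_0$, and $\sum_c|\nabla\zeta_c|^2\le CR^{-2}$. By Proposition~\ref{prop:relax}, the family $(\zeta_c\Phi)_c$ therefore lies, up to $o(1)$ in $\ell^2$-norm, in the range of $\Pi_0\one(|P-P_0|\le o(1))$. Proposition~\ref{prop:nearby}(i) and resolvent continuity then give
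\begin{equation}\label{eq:local}
\sum_c\|\Xi_c-\zeta_c\Phi\|^2=o(1).
\end{equation}

Now write $f_\eta(H,P)=\int\hat f_\eta(s,y)e^{-i(Hs-P\cdot y)}F\,ds\,dy$. Since $\eta R=T^\alpha$, the region $|(s,y)|>R$ contributes $O(T^{-\infty})$. In the remaining region, apply Proposition~\ref{prop:cone} with $d=R$ in the six coordinate directions. This shows that
\begin{equation}\label{eq:tail}
\|\one(|x-c|>7R)\Xi_c\|=O(T^{-\infty}).
\end{equation}

\emph{Passing to asymptotic fields.} The balls $|x-c|\le7R$ have bounded overlap, and $J_{\pi_c}$ commutes with $x$. Hence \eqref{eq:split}--\eqref{eq:tail} give $\psi_t=\sum_cJ_{\pi_c}\Xi_c+o(1)$. We have $F\Xi_c=\Xi_c$ and $\|(1\otimes H_f)\Xi_c\|\le C$. By \eqref{eq:tail} and Proposition~\ref{prop:cook}, each $J_{\pi_c}$ may therefore be replaced by $J^+_{\pi_c}$, with total error $O(T^{-\infty})$. Applying $Q$ and using \eqref{eq:J+}, we arrive at
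\begin{equation}\label{eq:Psi}
\psi_t=\Psi+o(1),\qquad\Psi:=\sum_cJ^+_{\pi_c}Q\Xi_c .
\end{equation}

\emph{Absence of later radiation.} If $h$ is supported in $|k|\ge\eta$, then $a_+(h)Q\Xi_c$ lies in $\K\otimes\F$. Its spectral support is disjoint from $S$, by the choice of $f_\eta$. So it vanishes. For any set $O\subset\{\omega\ge2\eta\}$, relation \eqref{eq:aJ} now yields
\begin{align*}
\|\one_OA^+J^+_{\pi_c}Q\Xi_c\|&\le\|\one_O\W\pi_c\|\big(\|\pi_c\ba_+Q\Xi_c\|+\|\pi_c(1\otimes\ba)Q\Xi_c\|\big)\\
&\le CT\,\|\one_O\W\pi_c\| .
\end{align*}
The last step uses the energy bounds and the fact that $|k|\ge T^{-2}/2$ on $\Ran\pi_c$. In particular $\|\one(\omega\ge2\eta)A^+\Psi\|\le CT^4$.

Take $O=\{\omega\ge2\eta,\ \rho\le-3t\}$. On $O_c$ we have $\rho\ge-2t$, and $\eta t\ge T^\alpha$. By \eqref{eq:kernel},
\[
\|\one_O\W\pi_c\|\le\sqrt2\,\|\one_O\W\W^*\one_{O_c}\|=O(T^{-\infty}).
\]
Hence $\one_OA^+\Psi=O(T^{-\infty})$.

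Let $f\in C_0^\infty((-\infty,\Sigma'))$ be equal to $1$ near $\lambda_0$, and put $\ph=e^{-iH(t'-t)}f(H)\Psi$. Then $\ph\in\Ran E_{\Sigma'}$, and $\ph=\psi_{t'}+o(1)$ by \eqref{eq:Psi}. On the shells $\omega\ge2\eta$ we have $A^+\ph=\int\hat f(s)\,\U_{t'-t+s}A^+\Psi\,ds$. The range $|s|>t$ contributes $O(T^{-\infty})$. Since $t'-5t=b't'$, we conclude that
\[
\one(\omega\ge2\eta,\ \rho\le b't')\,A^+\ph=O(T^{-\infty}).
\]
Proposition~\ref{prop:photon}(i),(iii) now gives $\|\one(2\eta\le\omega\le\delta,\ u>0,\ \rho\le b't')A\ph\|=o(1)$. Points with $u\le0$ are excluded by Step 1(a). This proves Step 3.

\medskip
\emph{Step 4. At some time $t\in[T,CT]$ it is typical that all points with $\omega\le\delta$ lie in $O(0,bt)$.}

Suppose that $\mathsf E(\gamma,t)$ holds, and let $\eta$ and $t'$ be as in Step 3. Since $\gamma\ge\frac14$, $\mu\le1$ and $\alpha=\mu/16$, we have
\[
(\gamma-\alpha)(1+\mu)\ge\gamma+2\alpha,\qquad(\gamma-\alpha)\mu\ge3\alpha .
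\]
So Step 1(b) applies with $2\eta$ in place of $\eta$ and with any $a\le CT^{\gamma+\alpha}$. It follows that, typically at time $t'$, the points with $\omega\le2\eta$ have $u>a+T^\alpha/\omega$. By Step 3, the points with $2\eta\le\omega\le\delta$ typically have $\rho>b't'$, and hence $u>(b'-b)t'$. For these shells $T^\alpha/\omega\le T^\gamma=o(t')$.

If $\gamma+\alpha<1$, take $a=9T^{\gamma+\alpha}$. Then $\mathsf E(\gamma+\alpha,t')$ holds. If $\gamma+\alpha\ge1$, take $a=2t'$. Then all points with $\omega\le\delta$ typically have $\rho\ge bt'+T^\alpha/\omega$, which, with Step 1(a), is the claim. Starting from Step 2, we reach the second case after at most $1/\alpha$ rounds.

\medskip
\emph{Step 5. The contradiction.}

Let $t$ be as in Step 4, and let $\Phi$ be given by \eqref{eq:Phi}. Lemma~\ref{lm:proj} and \eqref{eq:JJ} provide a single finite-rank projection $\pi\le2q_{O(0,bt)}$ with $\psi_t=J_\pi\Phi+o(1)$. By \eqref{eq:T} and Proposition~\ref{prop:relax}, $\Phi=F\one(|x|\le bt)\Phi+o(1)$. Proposition~\ref{prop:cook} therefore gives
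\[
\psi_t=J^+_\pi F\one(|x|\le bt)\Phi+o(1).
\]
Apply $Q$ and use \eqref{eq:J+}. We obtain
\[
1=\|Q\psi_t\|\le\|Q\Phi\|+o(1).
\]
But $\Phi=\one(|P-P_0|\le o(1))\Pi_0\Phi+o(1)$ by Proposition~\ref{prop:relax}. So $\|Q\Phi\|=o(1)$ by Proposition~\ref{prop:nearby}(ii). This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
By Lemma~\ref{lm:speed}(c), Hypothesis 2 holds at an energy slightly above $\Sigma$, uniformly for small $|g|$. We apply the preceding sections at that energy, with $\Sigma'=\Sigma$. The constants in Proposition~\ref{prop:cone} are then uniform in $g$ (see Appendix~\ref{app:cone}), and hence so is the constant $C$ in Lemma~\ref{lm:compact}(ii).

Every unit eigenvector $\ph$ of $H(P)$ with eigenvalue below $\Sigma$ thus satisfies $\|N^{1/2}\ph\|\le C|g|$. For small $|g|$ this gives $|\la0|\ph\ra|^2>\frac12$. Two such vectors cannot be orthogonal. So there is at most one eigenvalue below $\Sigma$, and it is simple.

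It remains to show that $E(P)$ is an eigenvalue when $E(P)<\Sigma$. Take $\K=\Hsc$. By resolvent continuity, $(E(P),P)\in S$ and $S\subset\{(\lambda,P'):\lambda\ge E(P')\}$. Using trial states from the bottom of the spectrum of $H(P')$, we get
\[
E(P'+q)\le E(P')+\beta|q|+C|q|^2\qquad\text{whenever }E(P')<\Sigma .
\]
Suppose that $E(P')\le E(P)-b|P-P'|$ for some $P'\ne P$. Iterate the last inequality in small steps along the segment from $P'$ to $P$; the energy stays below $\Sigma$ on the way. This yields $E(P)\le E(P')+\beta|P-P'|$, which is impossible. Hence $(E(P),P)$ is a minimal point of $S$, and Proposition~\ref{prop:relax} shows that $E(P)$ is an eigenvalue.
\end{proof}

\section{Outlook}\label{sec:out}

The most important case that we have not been able to treat is $\mu=0$, the infrared-singular Nelson model. There the statement itself must change. The fiber Hamiltonians have no ground states in Fock space \cite{Da}, and the scattering states constructed by Pizzo \cite{Pi} contain infinitely many photons. Our proof breaks down at Lemma~\ref{lm:compact} and at Step 1, since the sums $\sum_\omega\omega^{2\mu}$ diverge. One would have to subtract a velocity-dependent photon cloud in every shell. Completeness of Pizzo's states remains open.

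We also prove nothing about a non-relativistic electron that is faster than light, and the argument gives no rate of convergence.

\appendix
\section{Maximal Velocity of the Electron}\label{app:cone}

We prove Proposition~\ref{prop:cone} with an exponential weight, in the manner of Combes and Thomas \cite{CT}. We take $s\ge0$, the other sign being identical, and we may assume that $d$ is large.

Let $X=e\cdot x$, and let $X_0$ be its integer part. For a bounded operator $B$ put $B_{ij}=\one(X_0=i)B\one(X_0=j)$. If $f\in C_0^\infty(\R)$, then
\[
e^{-i\tau X}f(H)e^{i\tau X}=f\big(H+\Omega(p+\tau e)-\Omega(p)\big)
\]
is norm smooth in $\tau$, by Hypothesis 0 and the Helffer--Sj\"ostrand formula. So all iterated commutators of $f(H)$ with $X$ are bounded, and
\begin{equation}\label{eq:blocks}
\|f(H)_{ij}\|\le C_n\la i-j\ra^{-n}\qquad\text{for all }n .
\end{equation}

Choose $F_1\in C_0^\infty((-\infty,\Sigma);[0,1])$ with $F_1F=F$, and put $B=F_1(H)e^{-iH\tau}F_1(H)$. Since $i[H,X]=e\cdot\nabla\Omega$, Hypothesis 2 gives $\|[X,B]\|\le\beta\tau+2\|[X,F_1(H)]\|$. Hence $\|[X_0,B]\|\le\beta\tau+C$, with $C$ independent of $\tau$. Pick $b_1\in(\beta,b)$, and fix $\tau$ so large that $\|[X_0,B]\|\le b_1\tau$.

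Write $s=m\tau+s'$ with $m\in\mathbb N\cup\{0\}$ and $0\le s'<\tau$. Then $e^{-iHs}F(H)=B^mB'$, where $B'=e^{-iHs'}F(H)$. Both $B$ and $B'$ satisfy \eqref{eq:blocks}, uniformly in $s'$.

Let $B_d$ and $B_d'$ be obtained by deleting the blocks with $|i-j|>\sqrt d$. This changes $B$, $B'$ and $[X_0,B]$ by $O(d^{-\infty})$. Since $\|B\|\le1$ and $m\le d/(b\tau)$, it follows that $\|B^mB'-B_d^mB_d'\|=O(d^{-\infty})$.

Put $\eps=d^{-1/2}$. Using $|e^y-1-y|\le y^2$ for $|y|\le1$, together with \eqref{eq:blocks}, we get
\[
\|e^{\eps X_0}B_de^{-\eps X_0}\|\le1+\eps b_1\tau+C\eps^2,\qquad\|e^{\eps X_0}B'_de^{-\eps X_0}\|\le C .
\]
Therefore
\begin{align*}
\|\one(X\ge a+d)B_d^mB_d'\one(X\le a)\|&\le C\exp\big(-\eps d+m\eps b_1\tau+Cm\eps^2\big)\\
&\le Ce^{-(1-b_1/b)\sqrt d}.
\end{align*}
This proves the proposition. The constants depend only on $\Omega$, $\kappa$, $\Sigma$, $F$, $b$, and on upper bounds for $\beta$ and $|g|$. \qed

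\end{document}
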